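\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{algorithm}[theorem]{Algorithm}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Exact simulation of L\'evy area in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give an algorithm that samples the L\'evy area of a $d$-dimensional
Brownian motion exactly, conditionally on its endpoint. The running time has
mean $O(d^{11/3})$ and finite variance, uniformly in the endpoint. We start
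from the representation of step-two hypoelliptic heat kernels as Gaussian
mixtures and turn it into a series of nonnegative terms, each involving
finitely many normal variables. A parallel construction samples uniformly
elliptic diffusions with bounded smooth coefficients exactly, in polynomial
expected time.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

In \cite{GL}, Gaines and Lyons showed how to generate the increment of a planar
Brownian motion together with its L\'evy area. Their method depends on the area
being a single real number. In dimension $d\geq3$ there are $d(d-1)/2$
dependent areas, and the methods developed for this case
\cite{KPW,W,MR,FH} are approximate, with a cost that tends to infinity as the
error tends to zero. Efficient exact sampling has remained an open problem.
Indeed, \cite{JTT} records that for $d>2$ no fast algorithm is known even for
almost exact sampling.

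Our purpose is to solve this problem in every dimension. The tool comes from
another subject. Driver, Eldredge and Melcher \cite{DEM}, extending an identity
of Yor \cite{Y}, wrote the heat kernel of a step-two nilpotent group as an
average of Gaussian densities, and used this to prove quasi-invariance and
smoothness in infinite dimensions. We show that such an average lies above an
explicit multiple of one Gaussian density, and that the difference splits into
nonnegative pieces which can be sampled.

\subsection{Simulation of stochastic differential equations}

We first recall why the area is needed. When the noise vector fields of an
equation do not commute, a scheme using only the Brownian increments over $n$
equal steps has in general a strong error of order at least $n^{-1/2}$
\cite{CC}. The Milstein scheme has error $O(n^{-1})$, but requires the area at
each step \cite{KP}. With the truncated Fourier series of Kloeden, Platen and
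Wright \cite{KPW}, an error $\varepsilon$ still costs $\varepsilon^{-2}$
operations. Wiktorsson \cite{W} replaced the tail of the series by a Gaussian
matrix and lowered the cost to $\varepsilon^{-3/2}$. Mrongowius and R\"o\ss ler
\cite{MR} improved the constant; see \cite{KR} for a comparison. Davie
\cite{Da} and Flint and Lyons \cite{FL} obtain orders above $1/2$ in a
Wasserstein sense, by substituting simpler variables for the area.

The characteristic function of the area is explicit, so for fixed $d$ one could
try to combine numerical Fourier inversion with the series method of
\cite{De}. This calls for quadrature in dimension $d(d-1)/2$. We ask instead for
an exact algorithm whose expected cost is polynomial in $d$.

A related problem is to sample the solution of the equation exactly. The method
of Beskos and Roberts \cite{BR} applies when the equation can be transformed to
one with constant diffusion matrix and gradient drift. Blanchet and Zhang
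\cite{BZ} gave the first algorithm for general multivariate elliptic
diffusions. It terminates almost surely, but its expected running time is
infinite.

\subsection{L\'evy area and the model of computation}

\begin{definition}
Let $B$ be a standard Brownian motion in $\R^d$, $d\geq2$. Its \textbf{L\'evy
area} is the skew-symmetric matrix $A$ with entries
\[
A_{ij}=\frac12\int_0^1\big(B^i_t\,dB^j_t-B^j_t\,dB^i_t\big).
\]
We write $\nu_x$ for the conditional law of $A$ given $B_1=x$, in the version
that is weakly continuous in $x$.
\end{definition}

\begin{definition}
We use the real-number model customary in random variate generation \cite{De}.
An arithmetic operation, a comparison, an evaluation of $\sqrt{\cdot}$, $\exp$
or $\log$, and a draw of a uniform or standard normal variable each cost one
unit. An algorithm is \textbf{exact} for a law if it stops almost surely and its
output has that law.
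\end{definition}

\begin{notation}
For matrices, $\|\cdot\|$ is the Hilbert--Schmidt norm, $\|\cdot\|_{op}$ is the
operator norm, and $\preceq$ is the order of quadratic forms. Let $\gamma$ be
the standard normal density on $\R^d$. For a positive definite $d\times d$
matrix $S$, let
\[
g_S(Y):=(2\pi)^{-d^2/2}(\det S)^{-d/2}\exp\Big(-\frac12\tr Y^TS^{-1}Y\Big),
\qquad Y\in\R^{d\times d}.
\]
This is the density of a matrix with independent $N(0,S)$ columns. It can be
evaluated or sampled in $O(d^3)$ operations by Cholesky factorization. The
letters $C$ and $c$, and the constants in $O(\cdot)$, are absolute unless we say
otherwise.
\end{notation}

\subsection{Summary of results}

Our main result, Theorem \ref{t.main}, is that Algorithm \ref{alg} is exact for
$\nu_x$ and that its cost $\mathcal{T}$ satisfies
\[
\PP\big(\mathcal{T}>\tau d^{11/3}\big)\leq C\tau^{-3}
\qquad\text{for all } \tau>0,\ d\geq2,\ x\in\R^d .
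\]
Consequently the heat kernel measure of every step-two Carnot group can be
sampled exactly in polynomial expected time (Corollary \ref{c.group}). Also, the
Milstein scheme reaches error $\varepsilon$ at expected cost
$O(\varepsilon^{-1})$, with no commutativity or nondegeneracy assumption
(Corollary \ref{c.milstein}).

In Section \ref{s.mix} we use the identity of \cite{DEM} to reduce the problem to
sampling the density $\E g_M$, where $M=\sum_kk^{-2}\zeta_k\zeta_k^T$ and the
$\zeta_k$ are independent Gaussian vectors. Let $M_k$ be the conditional mean of
$M$ given the first $k$ of these. Then $\E g_{M_k}$ corresponds to Wiktorsson's
approximation. The differences $\E g_{M_k}-\E g_{M_{k-1}}$ change sign, so
choosing one of them at random gives an unbiased estimator, in the manner of
Rhee and Glynn \cite{RG}, but does not give a sample. Our main step is to shrink
both the covariance and the mass. For suitable $\beta_k\downarrow1$ we show that
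\begin{equation}\label{e.q}
q_k:=\beta_k^{-d^2/2}\,g_{M_k/\beta_k}
\end{equation}
is a submartingale at every point $Y$, from a stopping time onward. A small ball
estimate in Section \ref{s.est} controls the stopping time. Section
\ref{s.step} proves the submartingale inequality and samples its defect, and
Section \ref{s.alg} assembles the algorithm.

In Section \ref{s.ell} we use the same device, a minorant with an explicit
nonnegative defect, for uniformly elliptic diffusions. Under global bounds on
the coefficients, Theorem \ref{t.ell} gives an exact algorithm whose expected
cost is polynomial in the dimension. As far as we know, neither theorem has a
predecessor with polynomial expected cost.

\section{L\'evy area as a Gaussian mixture}\label{s.mix}

The following identity is \cite[Theorem 2.1]{DEM}. The planar case is due to Yor
\cite{Y}.

\begin{theorem}\label{t.yor}
If $\Omega$ is a skew-symmetric $d\times d$ matrix and $f$ is bounded and
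measurable, then
\[
\E\Big[f(B_1)\,e^{i\int_0^1\Omega B_t\cdot dB_t}\Big]
=\E\Big[f(B_1)\,e^{-\frac12\int_0^1|\Omega B_t|^2dt}\Big].
\]
\end{theorem}

\begin{notation}\label{n.zeta}
Fix $x\in\R^d$ and put
\[
\Gamma:=(I+2xx^T)^{1/2}=I+\frac{2xx^T}{1+\sqrt{1+2|x|^2}},\qquad
\zeta(\eta):=\Gamma^{-1}(\eta+\sqrt2\,x).
\]
Let $\eta_1,\eta_2,\dots$ be independent standard normal vectors in $\R^d$,
with natural filtration $(\mathcal F_k)$. Set $\zeta_k:=\zeta(\eta_k)$, so that
$\E\zeta_k\zeta_k^T=I$, and
\[
M:=\sum_{k=1}^\infty k^{-2}\zeta_k\zeta_k^T .
\]
Almost surely the series converges, since its trace has finite mean, and $M$ is
positive definite.
\end{notation}

\begin{proposition}\label{p.mix}
If $Y$ has density $\E g_M$, then $\frac1{2\pi}(\Gamma Y-Y^T\Gamma)$ has law
$\nu_x$.
\end{proposition}

\begin{proof}
Let $\rho:=\int_0^1B_tB_t^T\,dt$, and let $Z$ have conditional density $g_\rho$
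given $B$. For skew-symmetric $\Omega$ we have
$\tr(\Omega A)=\int_0^1\Omega B_t\cdot dB_t$. Given $B$, the variable
$\tr(\Omega\,\frac12(Z-Z^T))=\tr(\Omega Z)$ is centered normal with variance
$\int_0^1|\Omega B_t|^2dt$. By Theorem \ref{t.yor}, the pairs $(B_1,A)$ and
$(B_1,\frac12(Z-Z^T))$ therefore have the same law.

Given $B_1=x$, the path $B_t-tx$ is a Brownian bridge. The coefficients of $B$
in the orthonormal basis $(-1)^{k+1}\sqrt2\sin(k\pi t)$ of $L^2[0,1]$ are then
jointly distributed as $(\eta_k+\sqrt2x)/(k\pi)$. By Parseval's identity, $\rho$
has the conditional law of $\pi^{-2}\Gamma M\Gamma$, and so $Z$ has the
conditional law of $\pi^{-1}\Gamma Y$. This law is weakly continuous in $x$.
\end{proof}

\begin{remark}
The same mixture can be read from the Fourier series of the area, and in that
form it underlies the approximations of \cite{W,MR}. The tail of the series for
$A$ after $k$ terms has fluctuations of order $k^{-1/2}$, whereas that of the
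series for $M$ has fluctuations of order $k^{-3/2}$. The square of the latter
rate is the tail exponent in our main theorem.
\end{remark}

\section{Estimates on the random covariance}\label{s.est}

\subsection{A single term}

\begin{lemma}\label{l.U}
Let $\alpha>0$, let $R$ be a $d\times d$ matrix with $\|R\|_{op}\leq1$, and put
\[
U=U(\eta):=\alpha R\big(\zeta(\eta)\zeta(\eta)^T-I\big)R^T .
\]
For every $\eta$ we have $U\succeq-\alpha I$ and
$\|U\|^2\leq\alpha^2(|\eta|^4+d)$. If $\eta$ is standard normal, then $\E U=0$
and
\begin{equation}\label{e.V}
V:=\E U^2=\alpha^2R\big[Q+(\tr Q)I-2(v^TQv)\,vv^T\big]R^T\preceq(d+1)\alpha^2I,
\end{equation}
where $Q=R^TR$ and $v=\sqrt2\,\Gamma^{-1}x$.
\end{lemma}

\begin{proof}
The lower bound on $U$ and the identity $\E U=0$ are clear. The $d\times(d+1)$
matrix $\Gamma^{-1}[\,I\ \ \sqrt2x\,]$ has orthonormal rows, so
$|\zeta|^2\leq|\eta|^2+1$. Hence
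\[
\|\zeta\zeta^T-I\|^2=(|\zeta|^2-1)^2+d-1\leq|\eta|^4+d .
\]
The vector $\zeta$ is Gaussian with mean $v$ and second moment matrix $I$, so
its coordinates satisfy
\[
\E\,\zeta^i\zeta^j\zeta^k\zeta^l
=\delta_{ij}\delta_{kl}+\delta_{ik}\delta_{jl}+\delta_{il}\delta_{jk}
-2v_iv_jv_kv_l .
\]
This gives the formula for $V$. The inequality follows from
$0\preceq Q\preceq I$.
\end{proof}

\subsection{A small ball estimate}

As in \cite[Section 5]{DEM}, we must show that the covariance is rarely close to
singular. Here we need a bound that is explicit in $d$ and that the algorithm
can check.

\begin{notation}\label{n.N}
Let
\[
H_k:=\sum_{l\leq k}l^{-2}\zeta_l\zeta_l^T,\qquad
M_k:=H_k+\Big(\frac{\pi^2}6-\sum_{l\leq k}l^{-2}\Big)I=\E[M\mid\mathcal F_k].
\]
Let $N$ be the first $n\in\{d,2d,4d,\dots\}$ for which $H_n-(d/n)^{3/2}I$ is
positive definite, and put $\mu:=(d/N)^{3/2}$.
\end{notation}

Thus $N$ is a stopping time, and
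\begin{equation}\label{e.lower}
M_k\succeq H_N\succeq\mu I\qquad\text{for all }k\geq N .
\end{equation}

\begin{lemma}\label{l.N}
We have $\E N^3\leq Cd^5$ for all $d$ and $x$.
\end{lemma}

\begin{proof}
For each unit vector $e$, the variable $e\cdot\zeta_l$ is normal with second
moment one. So the $\zeta_l$ are isotropic, and sub-Gaussian with an absolute
constant. For such vectors, \cite[Theorem 5.39]{V} states that the smallest
singular value of the matrix with rows $\zeta_1,\dots,\zeta_m$ is at least
$\sqrt m-C\sqrt d-t$, outside an event of probability at most $2e^{-ct^2}$.
Taking $t=\sqrt m/4$ and changing the constants, we get
\[
\PP\Big(\sum_{l\leq m}\zeta_l\zeta_l^T\succeq\frac m4I\Big)\geq1-2e^{-cm}
\qquad\text{for }m\geq Cd .
\]
Let $n=\tau d^{5/3}$ belong to $\{d,2d,4d,\dots\}$, with $\tau$ larger than a
suitable absolute constant $\tau_0\geq1$. Take $m=\lfloor\tau d/8\rfloor\leq n$.
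On the event above,
\[
H_n\succeq\frac1{4m}I\succeq\frac2{\tau d}I,
\qquad\text{while}\qquad(d/n)^{3/2}=\frac1{\tau^{3/2}d}.
\]
Therefore $\PP(N>n)\leq2e^{-c'\tau}$ with $c'$ absolute. Summing
$(2n)^3\PP(N>n)$ over these $n$ and adding $(2\tau_0d^{5/3})^3$ proves the
lemma.
\end{proof}

\section{A Gaussian minorant and its defect}\label{s.step}

\subsection{Gaussian envelopes}

We will use repeatedly that, for a symmetric matrix $J$ and $G\sim g_I$,
\begin{equation}\label{e.mom}
\E\tr(G^TJG)=d\tr J,\qquad\operatorname{Var}\tr(G^TJG)=2d\|J\|^2 .
\end{equation}

\begin{lemma}\label{l.env}
Let $P(G)=\tr(G^TJG)+b$ with $J$ symmetric, and let $\sigma^2=\int P^2g_S$. In
$O(d^3)$ operations one can compute positive definite matrices $S_\pm$ such that
$h:=\frac12(g_{S_+}+g_{S_-})$ satisfies
\[
P^2g_S\leq11\sigma^2h,\qquad|P|\,g_S\leq11\sigma h .
\]
\end{lemma}

\begin{proof}
After a change of variables by a Cholesky factor of $S$, we may assume $S=I$. If
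$J=0$, take $S_\pm=I$. Otherwise let $\omega^2=2d\|J\|^2$ and write
$P=\E P+\omega z$. By the Cauchy--Schwarz inequality,
$P^2\leq\sigma^2(1+z^2)$, and hence also $|P|\leq\sigma(1+z^2)$.

Since $\|J/\omega\|^2=1/(2d)\leq1/4$, the matrices
$S_\pm:=(I\mp J/\omega)^{-1}$ are positive definite. Using
$-\log(1-t)-t\leq t^2$ for $|t|\leq1/2$, we find
\[
e^{\pm z/2}g_I
=\det(I\mp J/\omega)^{-d/2}\,e^{\mp d\tr J/(2\omega)}\,g_{S_\pm}
\leq e^{1/4}g_{S_\pm}.
\]
Finally, $1+z^2\leq8\cosh(z/2)$ and $8e^{1/4}<11$.
\end{proof}

\subsection{One step of the series}

\begin{proposition}\label{p.step}
Let $U$ be as in Lemma \ref{l.U}, suppose that
\begin{equation}\label{e.hyp}
3d\alpha^2\leq\varepsilon\leq2d^{-2},
\end{equation}
and put $u(G):=g_I(G)\,e^{-\varepsilon\|G\|^2/2}$. Then $\E g_{I+U}\geq u$
everywhere. The probability density proportional to $\E g_{I+U}-u$ can be
sampled by rejection. Each trial costs $O(d^3)$ operations and succeeds with
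probability at least $2^{-16}$.
\end{proposition}

\begin{proof}
By \eqref{e.hyp}, \eqref{e.V} and $d\geq2$, we have $\alpha\leq1/2$,
$\varepsilon\leq1/2$ and $2V\preceq\varepsilon I$. In particular, the
eigenvalues of $U$ are at least $-1/2$. Put $U':=U(I+U)^{-1}$ and
$\ell:=\log\det(I+U)$. Checking one eigenvalue at a time gives
\begin{equation}\label{e.scalar}
0\preceq U-U'\preceq2U^2,\qquad\|U'\|\leq2\|U\|,\qquad\tr U'\leq\ell\leq\tr U .
\end{equation}

\emph{Positivity.} With $W=GG^T$, define
\begin{align*}
D&:=\log\frac{g_{I+U}}u=-\frac d2\ell+\frac12\tr\big[(\varepsilon I+U')W\big],\\
m&:=\frac12\tr\big[U(W-dI)\big]-\tr\big[(U^2-V)W\big].
\end{align*}
For each fixed $G$, the function $m$ has mean zero with respect to
$\gamma(\eta)\,d\eta$. The difference of the two functions is
\[
F:=D-m=\frac d2(\tr U-\ell)+\tr(J_FW),\qquad
J_F:=U^2-\frac{U-U'}2+\frac\varepsilon2I-V .
\]
By \eqref{e.scalar} we have $0\preceq J_F\preceq U^2+\frac\varepsilon2I$ and
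$F\geq0$. Therefore
\begin{equation}\label{e.r}
r(\eta,G):=g_{I+U}-u\,(1+m)=u\,(e^D-1-D)+uF\geq0,
\end{equation}
and
\begin{equation}\label{e.marg}
\int r(\eta,G)\,\gamma(\eta)\,d\eta=\E g_{I+U}(G)-u(G).
\end{equation}
This proves the first assertion.

\emph{An envelope in $G$.} Let $\bar u:=g_{I/(1+\varepsilon)}$, so that
$u=(1+\varepsilon)^{-d^2/2}\bar u\leq\bar u$. Since
$e^D-1-D\leq\frac12D^2(1+e^D)$,
\begin{equation}\label{e.three}
r\leq\tfrac12D^2\bar u+\tfrac12D^2g_{I+U}+F\bar u .
\end{equation}
Fix $\eta$, and put $\delta:=\varepsilon d^2\leq2$ and $s:=\delta+d\|U\|^2$. By
\eqref{e.mom}, the means of $D$ under $\bar u$ and under $g_{I+U}$ are
\[
\frac d2(\tr U'-\ell)+\frac{\varepsilon d\,(d-\tr U')}{2(1+\varepsilon)}
\qquad\text{and}\qquad
\frac d2(\tr U-\ell)+\frac{\varepsilon d\,(d+\tr U)}2 .
\]
By \eqref{e.scalar}, each has absolute value at most
$d\|U\|^2+\delta/2+\varepsilon d^{3/2}\|U\|\leq2s$. The corresponding variances
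are $2d\|J\|^2$, where
\[
J=\frac{\varepsilon I+U'}{2(1+\varepsilon)}
\qquad\text{and}\qquad
J=\frac{\varepsilon I+(1+\varepsilon)U}2 .
\]
In both cases $2\|J\|\leq\varepsilon\sqrt d+2\|U\|$, so the variance is at most
$4s$. Thus the second moment of $D$ is at most $4s(1+s)$ under either density.

Under $\bar u$, the mean of $F$ is at most $d\|U\|^2+d\tr J_F\leq2s$, and its
variance is at most $2d\|J_F\|^2\leq(d\tr J_F)^2\leq s^2$. So its $L^2$ norm is
at most $3s$. Applying Lemma \ref{l.env} to the three terms of \eqref{e.three}
gives densities $h_1,h_2,h_3$ with
\begin{equation}\label{e.envG}
r\leq22s(1+s)(h_1+h_2)+33s\,h_3\leq99\,s(1+s)\,h_\eta,
\end{equation}
where $h_\eta:=\frac13(h_1+h_2+h_3)$ is an average of six Gaussian densities.

\emph{An envelope in $\eta$.} Let $y=|\eta|^2/d$. Lemma \ref{l.U},
\eqref{e.hyp} and the inequality $y^2\leq9e^{y/4}$ give
\[
s\leq\delta\Big(\frac76+\frac{y^2}3\Big)\leq5\delta e^{y/4},
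\qquad\text{and so}\qquad s(1+s)\leq55\,\delta e^{y/2}.
\]
If $\gamma'$ is the density of $N(0,\frac d{d-1}I)$, then
$e^{y/2}\gamma=(1-1/d)^{-d/2}\gamma'\leq2\gamma'$. Together with
\eqref{e.envG}, this shows that
\begin{equation}\label{e.final}
\gamma(\eta)\,r(\eta,G)\leq2^{14}\delta\,\gamma'(\eta)\,h_\eta(G).
\end{equation}

\emph{The sampler.} Draw $\eta\sim\gamma'$ and then $G\sim h_\eta$. Accept with
probability equal to the ratio of the left side of \eqref{e.final} to the right
side. By \eqref{e.V}, \eqref{e.r} and Lemma \ref{l.env}, this takes $O(d^3)$
operations. An accepted pair has density proportional to $\gamma r$, so by
\eqref{e.marg} its second component has the required law. By Bernoulli's
inequality, the total mass of $\gamma r$ is
\[
1-(1+\varepsilon)^{-d^2/2}\geq1-\frac1{1+\delta/2}\geq\frac\delta4 .
\]
Hence a trial succeeds with probability at least $2^{-16}$.
\end{proof}

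\section{Exact simulation of L\'evy area}\label{s.alg}

We keep Notations \ref{n.zeta} and \ref{n.N}. For $k\geq N$, put
\[
\beta_k:=\exp\Big(\frac{N^3}{d^2k^3}\Big),\qquad
c_k:=\beta_k^{-d^2/2}=\exp\Big(-\frac{N^3}{2k^3}\Big).
\]

\begin{algorithm}\label{alg}
The input is $d\geq2$ and $x\in\R^d$.
\begin{enumerate}
\item Generate $\zeta_1,\dots,\zeta_N$, testing positive definiteness at
$n=d,2d,4d,\dots$ by Cholesky factorization.
\item Draw a standard exponential variable $\mathcal E$. Let $K$ be the least
integer $k\geq N$ with $2\mathcal Ek^3\geq N^3$.
\item If $K=N$, draw $Y\sim g_{M_N/\beta_N}$.
\item If $K=k>N$, generate $\zeta_{N+1},\dots,\zeta_{k-1}$ and factor
$M_{k-1}=LL^T$. Draw $G$ by Proposition \ref{p.step} with
\begin{equation}\label{e.par}
R=\sqrt\mu\,L^{-1},\qquad\alpha=\frac1{\mu k^2},\qquad
\varepsilon=\frac{\beta_{k-1}}{\beta_k}-1,
\end{equation}
and put $Y=\beta_k^{-1/2}LG$.
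\item Return $\frac1{2\pi}(\Gamma Y-Y^T\Gamma)$.
\end{enumerate}
\end{algorithm}

\begin{theorem}\label{t.main}
For every $d\geq2$ and $x\in\R^d$, Algorithm \ref{alg} is exact for $\nu_x$. Its
cost $\mathcal T$ satisfies
\[
\PP\big(\mathcal T>\tau d^{11/3}\big)\leq C\tau^{-3}\qquad\text{for all }\tau>0.
\]
In particular, $\E\mathcal T\leq(\E\mathcal T^2)^{1/2}=O(d^{11/3})$.
\end{theorem}

\begin{proof}
Condition on $\mathcal F_N$. The vectors $\eta_{N+1},\eta_{N+2},\dots$ remain
independent and standard normal. They are independent of $K$, and
$\PP(K\leq k\mid\mathcal F_N)=c_k$ for $k\geq N$.

We first check that the parameters \eqref{e.par} are admissible for $k>N$. By
\eqref{e.lower}, $R^TR=\mu M_{k-1}^{-1}\preceq I$. Moreover,
\[
3d\alpha^2=\frac{3N^3}{d^2k^4}
\leq\frac{N^3}{d^2}\Big(\frac1{(k-1)^3}-\frac1{k^3}\Big)
=\log(1+\varepsilon)\leq\frac1{d^2},
\]
which implies \eqref{e.hyp}.

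Let $q_k=c_kg_{M_k/\beta_k}$, as in \eqref{e.q}. We have
$M_k=L(I+U(\eta_k))L^T$. The substitution $Y=\beta_k^{-1/2}LG$ therefore
transforms $q_k\,dY$ into $c_kg_{I+U(\eta_k)}\,dG$, and it transforms
$q_{k-1}\,dY$ into $c_{k-1}g_{I/(1+\varepsilon)}\,dG=c_ku\,dG$. By Proposition
\ref{p.step},
\[
r_k:=\E[q_k\mid\mathcal F_{k-1}]-q_{k-1}\geq0 .
\]
The mass of $r_k$ is $c_k-c_{k-1}=\PP(K=k\mid\mathcal F_N)$, and step (4)
samples $r_k/(c_k-c_{k-1})$. Similarly, step (3) occurs with probability $c_N$
and samples $q_N/c_N$. The conditional density of $Y$ given $\mathcal F_N$ is
thus
\[
q_N+\sum_{k>N}\E[r_k\mid\mathcal F_N]=\lim_{k\to\infty}\E[q_k\mid\mathcal F_N],
\]
with convergence in $L^1(dY)$. Almost surely $c_k\to1$ and $M_k/\beta_k\to M$,
so $\|q_k-g_M\|_{L^1}\to0$ by Scheff\'e's lemma. These norms are at most $2$,
and hence the limit above is $\E[g_M\mid\mathcal F_N]$. So $Y$ has density
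$\E g_M$, and exactness follows from Proposition \ref{p.mix}.

Generating $\zeta_l$ and updating $H_l$ costs $O(d^2)$. The test at $n$ costs
$O(d^3)$, which is $O(nd^2)$, and the tested values of $n$ form a geometric
sequence. Thus $\mathcal T\leq C(Kd^2+K'd^3)$, where $K'$ is the number of
trials in step (4). This number is stochastically dominated by a geometric
variable with parameter $2^{-16}$. Finally,
$\PP(K>k\mid\mathcal F_N)\leq(N/k)^3$ for every integer $k\geq1$, so
$\PP(K>k)\leq Cd^5k^{-3}$ by Lemma \ref{l.N}. The tail bound follows.
\end{proof}

\begin{remark}
We have not tried to optimize the constant $2^{-16}$. Its effect can be reduced
by starting the series at a multiple $n=jN$, with the same $\mu$, $\beta_k$ and
$c_k$. One then samples $g_{M_n/\beta_n}$ whenever $K\leq n$. The proof of
exactness is unchanged, and step (4) is entered with probability at most
$1/(2j^3)$.
\end{remark}

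\begin{corollary}[Step-two heat kernel measures]\label{c.group}
Let $\omega:\R^d\times\R^d\to\R^m$ be skew-symmetric and bilinear. For each
$T>0$, the law of $\big(B_T,\frac12\int_0^T\omega(B_t,dB_t)\big)$ can be sampled
exactly at expected cost $O(d^{11/3}+md^2)$.
\end{corollary}

\begin{proof}
Draw $x\sim\gamma$ and then $A\sim\nu_x$. By Brownian scaling, the pair
$\big(\sqrt Tx,\frac T2\sum_{i,j}A_{ij}\,\omega(e_i,e_j)\big)$ has the required
law.
\end{proof}

\begin{corollary}[The Milstein scheme at linear cost]\label{c.milstein}
Let $X$ solve $dX=b(X)\,dt+\sum_{i=1}^d\sigma_i(X)\,dB^i$ on $[0,1]$, with a
given starting point and with $b,\sigma_i\in C_b^3$. Suppose the coefficients and
their first derivatives can be evaluated. For each $n$ one can generate, at
expected cost $O(n)$, a sequence $\hat X_0,\dots,\hat X_n$ that can be coupled
with $X$ so that
\[
\E\max_{0\leq l\leq n}|X_{l/n}-\hat X_l|^2=O(n^{-2}).
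\]
Here the constants depend on the equation.
\end{corollary}

\begin{proof}
The increment and the double It\^o integrals over a step of length $h=1/n$ have
the joint law of $\sqrt h\,x$ and $h\big(\frac12(xx^T-I)+A\big)$, where
$x\sim\gamma$ and $A\sim\nu_x$. So $n$ calls to Algorithm \ref{alg} produce a
sequence with exactly the law of the Milstein scheme. The displayed bound is the
classical error estimate for that scheme \cite[Chapter 10]{KP}.
\end{proof}

\section{Exact simulation of elliptic diffusions}\label{s.ell}

For an elliptic diffusion, the law over a short time is already close to a
single Gaussian, and Theorem \ref{t.yor} is not needed. What carries over is the
plan of Section \ref{s.step}: we damp the Gaussian until its defect is
nonnegative, and then sample the defect.

There are earlier ideas of this kind. Ermakov, Nekrutkin and Sipin \cite{ENS}
use Levi functions to obtain mean value formulas with nonnegative kernels, from
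which they build Monte Carlo estimators for boundary value problems. The
parametrix method gives unbiased estimators with signed weights \cite{BK}.

\begin{notation}\label{n.ell}
Let $X$ be the diffusion on $\R^d$ with generator
$\mathcal L=\frac12\sum a_{ij}\partial_i\partial_j+\sum b_i\partial_i$, where
$a\in C_b^2$ is symmetric and $b\in C_b^1$. The formal adjoint is
$\mathcal L^*=\frac12\sum a_{ij}\partial_i\partial_j+\tilde b\cdot\nabla+\tilde c$,
with
\[
\tilde b_j=\sum_i\partial_ia_{ij}-b_j,\qquad
\tilde c=\frac12\sum_{i,j}\partial_i\partial_ja_{ij}-\sum_i\partial_ib_i .
\]
We assume that $a,\tilde b,\tilde c$ can be evaluated, and that we know a number
$\Lambda_0\geq1$ with
\begin{equation}\label{e.bounds}
\Lambda_0^{-1}I\preceq a\preceq\Lambda_0I,\quad
\|a(y)-a(y')\|_{op}\leq\Lambda_0|y-y'|,\quad
|\tilde b|,|\tilde c|\leq\Lambda_0 .
\end{equation}
\end{notation}

To take a step from a point $x$, factor $a(x)=LL^T$ and use the coordinates
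$y\mapsto x+Ly$. In these coordinates $a(0)=I$, and \eqref{e.bounds} holds with
$\Lambda:=\Lambda_0^3$ in place of $\Lambda_0$. The next two lemmas are stated in
these coordinates. For $0<s\leq1$, put
\begin{gather*}
\kappa:=8\Lambda^3,\qquad w:=y/\sqrt s,\qquad
\psi(w):=(12d\Lambda+|w|^2)^{3/2},\qquad z:=\kappa\sqrt s\,\psi(w),\\
q(s,y):=s^{-d/2}\gamma(w)\,e^{-z},\qquad
\lambda:=(\mathcal L^*q-\partial_sq)/q .
\end{gather*}

\begin{lemma}\label{l.sub}
For $0<s\leq1$ and all $y$, we have
$0\leq\sqrt s\,\lambda\leq\kappa\psi\,(3+z)$.
\end{lemma}

\begin{proof}
Let $e=a(y)-I$ and $v=ew/\sqrt s-\tilde b$. Differentiation gives
$\lambda=\lambda_0+\lambda_1+\lambda_2$, where
\begin{align*}
\lambda_0&=\frac{w\cdot ew-\tr e}{2s}-\frac{\tilde b\cdot w}{\sqrt s}+\tilde c,\\
\lambda_1&=\frac\kappa{2\sqrt s}\big(\psi+w\cdot\nabla\psi-\tr(a\nabla^2\psi)\big),\\
\lambda_2&=\frac{\kappa^2}2\nabla\psi\cdot a\nabla\psi+\kappa\,v\cdot\nabla\psi .
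\end{align*}
Since $\|e\|_{op}\leq\Lambda\min(1,\sqrt s|w|)$ and $s\leq1$,
\begin{gather*}
\sqrt s\,|\lambda_0|\leq\Lambda\Big(\frac{|w|^3+d|w|}2+|w|+1\Big)
\leq\Lambda\psi\leq\frac{\kappa\psi}8,\\
\sqrt s\,|v|^2\leq2\Lambda^2(|w|^3+1)\leq2\Lambda^2\psi .
\end{gather*}
Write $\varrho=\psi^{1/3}$, so that $\varrho^2\geq12d\Lambda$,
$\nabla\psi=3\varrho w$ and $0\preceq\nabla^2\psi\preceq6\varrho I$. Then
\[
0\leq w\cdot\nabla\psi\leq3\psi,\qquad
0\leq\tr(a\nabla^2\psi)\leq\psi/2,\qquad
\Lambda|\nabla\psi|^2\leq\psi^2 .
\]
Hence $\kappa\psi/4\leq\sqrt s\,\lambda_1\leq2\kappa\psi$. By ellipticity and
Young's inequality,
\[
-\frac\Lambda2|v|^2\leq\lambda_2\leq\kappa^2\Lambda|\nabla\psi|^2+\frac12|v|^2,
\]
so $-\kappa\psi/8\leq\sqrt s\,\lambda_2\leq\kappa\psi\,(z+1/8)$. Adding the three
estimates proves the lemma.
\end{proof}

\begin{lemma}\label{l.move}
Let $0<S\leq1$. There is a rejection sampler, with success probability $1/8$ and
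one evaluation of the coefficients per trial, whose output
$(\tau,Y)\in(0,S]\times\R^d$ has the following properties.
\begin{enumerate}
\item $\E f(\tau,Y)=f(0,0)$ whenever $f\in C_b^{1,2}([0,S]\times\R^d)$ and
$(\partial_s+\mathcal L)f=0$.
\item $\PP(\tau\geq\min(S,s_0))\geq1/2$, where
$s_0:=(24\kappa)^{-2}(12d\Lambda)^{-3}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $f$ as in (1), integration by parts gives
$\frac d{ds}\int fq\,dy=-\int f\lambda q\,dy$. Also $q(s,y)\,dy\to\delta_0$ as
$s\downarrow0$. Therefore
\begin{equation}\label{e.mean}
f(0,0)=\int f(S,y)\,q(S,y)\,dy+\int_0^S\!\!\int f\lambda q\,dy\,ds .
\end{equation}
Since $\lambda\geq0$, the case $f=1$ shows that the right side is integration
against a probability measure.

We express this measure in the variables $(w,z)\in\R^d\times(0,\infty)$. Let
$s=(z/(\kappa\psi(w)))^2$, and put $\tau=\min(s,S)$, $Y=\sqrt\tau\,w$ and
\[
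\theta(w,z):=
\begin{cases}
2\sqrt s\,\lambda(s,\sqrt s\,w)/(\kappa\psi(w)),&s<S,\\
1,&s\geq S.
\end{cases}
\]
For fixed $w$ we have $ds=2\sqrt s\,dz/(\kappa\psi)$, and the integral of
$e^{-z}$ over $\{s\geq S\}$ is $e^{-\kappa\sqrt S\psi}$. So the right side of
\eqref{e.mean} equals $\iint f(\tau,Y)\,\theta\,e^{-z}\gamma(w)\,dz\,dw$.

By Lemma \ref{l.sub}, $0\leq\theta\leq2(3+z)$. Draw $w\sim\gamma$, and draw $z$
from the density $\frac14(3+z)e^{-z}$, which is a mixture of the laws of one
exponential variable and of the sum of two. Accept with probability
$\theta/(2(3+z))$. The success probability is $1/8$, and (1) holds.

For (2), note that $2(3+z)e^{-z}\leq6$, and that Jensen's inequality gives
\[
\int\psi\gamma\leq\big((12d\Lambda+d)^2+2d\big)^{3/4}\leq2(12d\Lambda)^{3/2}.
\]
An accepted pair thus has $s<s_0$ with probability at most
$6\kappa\sqrt{s_0}\int\psi\gamma\leq1/2$.
\end{proof}

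\begin{theorem}\label{t.ell}
In the setting of Notation \ref{n.ell}, for every starting point $x_0$ and every
$T>0$, the law of $X_T$ can be sampled exactly. The number of trials has an
exponential tail and mean at most $C(1+T\Lambda_0^{27}d^3)$. The cost per trial
is $O(1)$ evaluations of the coefficients and $O(d^3)$ other operations.
\end{theorem}

\begin{proof}
Start from $(t_0,x_0)$ with $t_0=0$. While $t_j<T$, factor $a(x_j)=LL^T$, apply
Lemma \ref{l.move} with $S=\min(1,T-t_j)$, and put
$(t_{j+1},x_{j+1})=(t_j+\tau,x_j+LY)$. Return $x_j$ when $t_j=T$.

Given the past, each step has probability at least $1/2$ of either finishing or
advancing the time by at least $s_0$. So the number of steps is stochastically
dominated by a sum of $\lceil T/s_0\rceil$ independent geometric variables of
mean $2$. Each step takes a geometric number of trials of mean $8$,
independently of the accepted values. Since $1/s_0=O(\Lambda^9d^3)$, the
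assertions about the cost follow.

Let $\varphi\in C_c^\infty(\R^d)$. The coefficients of $\mathcal L$ are bounded
and Lipschitz, and $a$ is uniformly elliptic. By Schauder theory
\cite[Chapters 8 and 9]{Kr}, there is an $f\in C_b^{1,2}([0,T]\times\R^d)$ with
$(\partial_t+\mathcal L)f=0$ and $f(T,\cdot)=\varphi$. It\^o's formula gives
$f(0,x_0)=\E\varphi(X_T)$. By Lemma \ref{l.move}, the sequence $f(t_j,x_j)$,
stopped when $t_j=T$, is a bounded martingale. Hence the output $\hat X$
satisfies $\E\varphi(\hat X)=\E\varphi(X_T)$ for all such $\varphi$.
\end{proof}

Restarting the algorithm at successive observation times gives exact samples of
all finite-dimensional distributions of $X$.

\section{Conclusion}

We have used the Gaussian mixture representation of \cite{DEM} to sample L\'evy
area exactly, at an expected cost that is polynomial in the dimension and
uniform in the increment. Our results concern the real-number model. The
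constants are large, and we make no claim about speed in practice.

The exponent $11/3$ arises from about $d^{5/3}$ rank-one updates of a
$d\times d$ matrix. The size of the output gives a lower bound of order $d^2$,
and we do not know the best exponent.

It would also be useful to have a polynomial-time exact sampler for iterated
integrals of order three and higher, which enter strong schemes of higher order.
Our argument does not provide one, because we know of no counterpart of Theorem
\ref{t.yor} for those integrals. A nearer goal is to combine Sections
\ref{s.alg} and \ref{s.ell} and so treat diffusions that satisfy H\"ormander's
condition in step two.

\end{document}
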